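\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ed}{d_{\mathrm{edit}}}
\newcommand{\Match}{\mathrm{Match}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}
\title{$(1+o(1))$-approximations to edit distance in sublinear time\\ at all intermediate distances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $T\ge1$ we give a randomized algorithm that approximates the edit distance $d$ of two strings of length at most $n$ within a factor $1+o(1)$. For $d\ge 1$ its running time is
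\[
O\bigl(n^{1/T}\cdot\min\{\,n/d+\sqrt{nd},\ \ n/\sqrt d+d\,\}\bigr).
\]
The algorithm needs neither preprocessing nor an estimate of $d$. The bound is polynomially smaller than $n$ throughout the range $n^{\Omega(1)}\le d\le n^{1-\Omega(1)}$. Up to the factor $n^{1/T}$, it is optimal for $d\le n^{1/3}$ and linear in $d$ for $d\ge n^{2/3}$.
\end{abstract}

\section{Introduction}

The \emph{edit distance} $\ed(x,y)$ is the least number of insertions, deletions and substitutions of single symbols that turn $x$ into $y$. Chakraborty et al.~\cite{CDGKS} approximated it within a constant factor in truly subquadratic time. Kouck\'y and Saks~\cite{KS}, and independently Brakensiek and Rubinstein~\cite{BR}, reduced the time to $\tO(n^{1+1/T})$, with a factor $R(T)$ and an additive error $n^{1-\zeta(T)}$. Andoni and Nosatzki~\cite{AN} removed the additive error. Mao and Rubinstein~\cite{MR} obtained the factor $1+\epsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$, and a recent preprint of OpenAI~\cite{OAI} obtains it in time $n^{1+o(1)}$.

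All of these algorithms take at least linear time. We show that the factor $1+o(1)$ can be reached while reading only a polynomially small part of the input. Put
\[
F(n,k)=\min\{\,n/k+\sqrt{nk},\ \ n/\sqrt k+k\,\}.
\]
The model is the word RAM with random access to the strings, and each symbol fits in a word.

\begin{theorem}\label{thm:main}
For every $T\ge1$ there are $\zeta>0$ and a randomized algorithm with the following property. Given $n$ and strings $x,y$ of length at most $n$ with $d=\ed(x,y)$, with probability at least $1-1/n$ it stops within time $O(n^{1/T}F(n,d+1))$ and outputs $U$ with
\[
d\le U\le\bigl(1+(\log n)^{-\zeta}\bigr)\,d .
\]
\end{theorem}

Up to constant factors, $F$ behaves as follows.
\[
\begin{array}{c|c|c|c|c}
d&[1,n^{1/3}]&[n^{1/3},n^{1/2}]&[n^{1/2},n^{2/3}]&[n^{2/3},n]\\ \hline
F(n,d)&n/d&\sqrt{nd}&n/\sqrt d&d
\end{array}
\]
So the time never exceeds $O(n^{1+1/T})$, and on the far pairs studied in~\cite{KS} it is nearly linear in the distance itself. Telling $d$ randomly placed substitutions from $2d$ of them takes $\Omega(n/d)$ queries, so the first column is optimal. We do not prove optimality of the other columns. In particular, we leave open whether time about $n/d+d$ is possible for $n^{1/3}<d<n^{2/3}$. Unlike in~\cite{KS}, the output is an upper bound only with high probability. This cannot be avoided when most of the input is unread.

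\medskip\noindent{\bf Other prior work.}
Landau and Vishkin~\cite{LV} compute the distance exactly in time $O(n+d^2)$. Sublinear algorithms begin with Batu et al.~\cite{BEK}, and those of \cite{BEK,GKS,KoS,GKKS} need a polynomial gap to save a polynomial factor. Bringmann, Cassis, Fischer and Nakos~\cite{BCFN} reached a polylogarithmic gap. Bringmann, Cassis, Fischer and Kociumaka~\cite{BCFK} distinguish distance $k$ from $k(\log k)^{O(1/\epsilon)}$ in time $O(n/k^{1-\epsilon}+k^{2+\epsilon})$, which is sublinear only below $k=\sqrt n$. They ask whether a constant gap is possible in time $n^{o(1)}(n/k+\mathrm{poly}(k))$. We obtain such a bound, with $n^{1/T}$ for arbitrary $T$ as the overhead and with gap $1+o(1)$.

\medskip\noindent{\bf Reduction to a gap algorithm.}
Theorem~\ref{thm:main} follows from its decision version by a search described in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:gap}
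For every $T\ge1$ there are $\zeta>0$ and a randomized algorithm that, given also $k\in[1,n]$, runs in time $O(n^{1/T}F(n,k))$. With probability at least $2/3$, it accepts if $\ed(x,y)\le k$ and rejects if $\ed(x,y)>(1+(\log n)^{-\zeta})k$.
\end{theorem}

\subsection{Refinement routines}

We start from a gap algorithm of polylogarithmic quality and apply a refinement routine a constant number of times. The plan of the refinement is that of~\cite{OAI}, which in turn draws on the multiscale straightness argument of~\cite{MR}. Coarse estimates confine an optimal path to a narrow band at most scales. An entropy-regularized online learner then optimizes inside the band over a sequence of passes. It sees earlier passes in full and only samples the current one. The starting algorithm uses the shift tree and the precision sampling of Andoni, Krauthgamer and Onak~\cite{AKO}. We prove everything that we need from these works.

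Three further ingredients give sublinear time.
\begin{enumerate}
\item The starting algorithm runs a tournament among shifts. As a result it needs only about $k$ approximate equality tests between substrings.
\item The refinement does not use a fixed partition of $x$. Each subproblem is cut into parts of equal cost in a coarse metric, which we call a clock. This also keeps the work near $k$.
\item Different subproblems are now cut at different places. We make them share their random choices, so that the precise equality tests all fall in a small part of the input.
\end{enumerate}

\section{Preliminaries}

{\bf Conventions.}
Fix a constant $\gamma\in(0,1/10)$. We assume that $n$ is a power of 2 and is large in terms of $\gamma$, and we put $\lambda=\log_2 n$. Implied constants may depend on $\gamma$, except in the notation $n^{O(\gamma)}$. \emph{With high probability} (w.h.p.) means with probability $1-n^{-\omega(1)}$. All shifts and thresholds in the algorithms and their analysis have magnitude $n^{O(1)}$. Each procedure therefore has polynomially many relevant inputs, and we take union bounds over them without comment.

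\medskip\noindent{\bf Intervals.}
An interval $I=[t,t']$ has length $|I|=t'-t$ and \emph{positions} $t+1,\dots,t'$. We write $x_I=x_{t+1}\cdots x_{t'}$. The interval is \emph{dyadic} if it has the form $[i2^j,(i+1)2^j]$. We extend $y$ in both directions by a symbol that does not occur in $x$.

\medskip\noindent{\bf The alignment graph.}
Its vertices are the pairs $(t,s)$ of a \emph{time} $0\le t\le|x|$ and a \emph{shift} $s\in\mathbb Z$. There are edges of cost 1 from $(t,s)$ to $(t,s\pm1)$, which we call \emph{vertical}, and to $(t+1,s-1)$. The edge to $(t+1,s)$ costs 0 if $x_{t+1}=y_{t+s+1}$ and 1 otherwise.

A \emph{segment} is a pair $a=(u,v)$ of vertices $u=(t,s)$, $v=(t',s')$ with $t\le t'$. We write $I(a)=[t,t']$ and $\sigma(a)=s'-s$. The least cost of a path from $u$ to $v$ is $d(a)$, and $d(a)\ge|\sigma(a)|$.

\begin{proposition}\label{prop:graph}
If $t+s\le t'+s'$ then $d(a)=\ed(x_{[t,t']},y_{[t+s,t'+s']})$. Otherwise $d(a)=s-s'$.
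\end{proposition}
\begin{proof}
The stated value is the cost of some path. As a function of $v$ it vanishes at $u$, and along each edge it increases by at most the cost of the edge.
\end{proof}

Put $f(I,s)=\ed(x_I,y_{I+s})$. We use three standard facts: $f$ is monotone under inclusion of intervals, subadditive under their concatenation, and $2$-Lipschitz in $s$.

\medskip\noindent{\bf Gap algorithms.}
A \emph{gap algorithm of quality $\alpha$} takes a segment $a$ and a threshold $k\ge1$. W.h.p.\ it accepts if $d(a)\le k$ and rejects if $d(a)>\alpha k$.

\medskip\noindent{\bf Matching queries.}
Until Section~\ref{sec:match}, the strings are accessed only through queries $\Match(I,s,\beta)$. Here $\beta\in\cB=\{0,1,2,4,\dots,n\}$ is the \emph{tolerance}. The query accepts if $x_I=y_{I+s}$ and rejects if these strings differ in more than $\beta$ positions. The remaining answers are arbitrary, but they are fixed independently of the random variables introduced next.

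\medskip\noindent{\bf Shared random variables.}
For every \emph{tag} $\iota$ (a short tuple of integers) and every dyadic interval $K$, called the \emph{key}, let $\chi_x(\iota,K)$ and $\chi_y(\iota,K)$ be independent and uniform in $[0,1]$. They are generated to $\lambda^2$ bits on first use and stored. The algorithm runs in one of two modes:
\[
\chi(\iota,K,s)=\begin{cases}
\chi_x(\iota,K)&\text{in \emph{one-sided} mode},\\
\max\bigl\{\chi_x(\iota,K),\ \chi_y\bigl(\iota,K+|K|\lfloor s/|K|\rfloor\bigr)\bigr\}^2&\text{in \emph{two-sided} mode}.
\end{cases}
\]
In either mode, for fixed $s$ the variables $\chi(\iota,K,s)$ are independent and uniform in $[0,1]$. They are the only randomness in Sections~\ref{sec:start} and~\ref{sec:refine}. The mode plays no role before Section~\ref{sec:exposed}.

\section{A gap algorithm of polylogarithmic quality}\label{sec:start}

Let $b$ be the least power of 2 that is at least $\lambda^{10/\gamma}$. Put $H=\lceil\log_b n\rceil$, $N=\lambda^4$ and $\eta=1/\lambda$.

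\begin{theorem}\label{thm:start}
There is a gap algorithm $\cA_0$ of quality $\alpha_0=3b\lambda^2$ that w.h.p.\ uses at most $kn^{\gamma}$ steps and matching queries.
\end{theorem}

Fix the input segment $a$. Consider the $b$-ary tree with root $[0,b^H]$ whose nodes of height $h$ are dyadic intervals of length $b^h$. Write $I_K=K\cap I(a)$, and ignore children for which this has no positions. Let $\cK=\{0\}\cup\{(1+\eta)^i:i\ge0\}$, and let $\lfloor\beta\rfloor_\cB$ be the largest element of $\cB$ that is at most $\beta$.

\medskip\noindent{\bf The procedure $\Test(K,s,\theta,\beta)$.}
Here $\theta\in\cK$ and $\beta\in\cB$. If $\theta=0$, return $\Match(I_K,s,\beta)$. Otherwise, if $K$ is a leaf, accept.

In the remaining case let $K$ have height $h$. For each child $C$ and each $r\in[N]$ form a \emph{probe} $(C,\nu)$ with $\nu=2\chi((h,r),C,s)$. Define
\[
\varphi(C,s',\beta')=\min\{\theta'\in\cK:\ \Test(C,s',\theta',\beta'')\text{ accepts for all }\beta''\in\cB,\ \beta''\ge\lfloor\beta'\rfloor_\cB\}.
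\]
This is nonincreasing in $\beta'$. The probe \emph{fails at $s'$} if $\varphi(C,s',\beta\nu)>\theta\nu$. We decide this by trying the values $\theta'\le\theta\nu$ in increasing order.

The \emph{candidates} are initially all integers within $3\theta$ of $s$. A candidate is discarded as soon as more than $N/2$ probes have failed at it.
\begin{enumerate}
\item Evaluate the probes with $\theta\nu<1$ at every candidate.
\item For $j=0,1,\dots$ with $2^j\le2\theta$, run round $j$. In each block $\{i2^j,\dots,(i+1)2^j-1\}$ keep only one candidate, with the fewest failures so far. Then evaluate the probes with $2^j\le\theta\nu<2^{j+1}$ at the remaining candidates.
\item Accept if a candidate survives.
\end{enumerate}

\begin{lemma}\label{lem:test}
W.h.p.\ the following hold for every call.
\begin{description}
\item[Soundness.] If it accepts, then $f(I_K,s)\le\lambda(\theta+\beta)$.
\item[Completeness.] Suppose that a path of cost $\kappa\le\theta/(b\lambda)$ spans the times $I_K$ and starts at a shift $s^*$ with $|s-s^*|\le3\theta$. Then the call accepts.
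\item[Work.] The thresholds $\theta'$ of its direct subcalls sum to at most $\lambda^8\theta$.
\end{description}
\end{lemma}

\begin{proof}
All claims are immediate for $\theta=0$ and for leaves. Each Chernoff bound below has failure probability $e^{-\Omega(\eta^2N)}=n^{-\omega(1)}$.

\emph{Soundness.} We prove the bound $A_h(\theta+\beta)$, where $A_0=1$ and $A_h=(1+\eta)A_{h-1}+6\le\lambda$. Put $Q=A_{h-1}(\theta+\beta)$. By induction, a probe fails at $s'$ if $\nu<f(I_C,s')/Q$. If $\sum_Cf(I_C,s')>(1+\eta)Q$, the expected number of such probes is at least $(1+\eta)N/2$, so $s'$ does not survive. A survivor therefore gives $f(I_K,s)\le(1+\eta)Q+6\theta$.

\emph{Completeness.} We prove it whenever $\theta\ge B_h\kappa$, where $B_0=1$ and $B_h=(1+\eta)^2(B_{h-1}+b)\le b\lambda$. Cut the path into subpaths of costs $\kappa_C$ spanning the intervals $I_C$. Each starts within $\kappa$ of $s^*$. Call a probe \emph{risky} if $\theta\nu<(1+\eta)(B_{h-1}\kappa_C+\kappa)$. The expected number of risky probes is at most $N/(2+2\eta)$, so w.h.p.\ there are at most $N/2$.

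A probe that is not risky does not fail at any $s'$ with $|s'-s^*|\le\theta\nu$. Indeed, if $\theta\nu<1$ then $\kappa=0$ and $s'=s^*$, so $\theta'=0$ works. Otherwise the largest $\theta'\le\theta\nu$ in $\cK$ satisfies $\theta'\ge B_{h-1}\kappa_C+\kappa$ and $3\theta'\ge\theta\nu+\kappa$, and the induction hypothesis applies.

It follows by induction on $j$ that, after round $j$, the block of $s^*$ holds a candidate whose number of failures is at most the number of risky probes handled so far. Hence some candidate survives.

\emph{Work.} Fix $j$ and a shift $s'$, and put $c_C=\min\{\varphi(C,s',\beta2^j/\theta),2^j\}$. These numbers depend only on $\Match$ and on tags of smaller height, so they are independent of the probes. By monotonicity of $\varphi$, each probe with $\theta\nu<c_C$ fails at $s'$, and it is handled before round $j$. If $\sum_Cc_C>2\theta$, the expected number of these probes exceeds $N$, so $s'$ does not reach round $j$.

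Suppose that $\sum_Cc_C\le2\theta$. A probe of round $j$ has $\min\{\varphi(C,s',\beta\nu),\theta\nu\}\le2c_C\le2^{j+1}$. The sum of $2c_C$ over these probes has expectation at most $2N2^j$, so w.h.p.\ it is at most $4N2^j$. Evaluating such a probe uses thresholds of total $O(\lambda^2c_C)$. There are $O(\theta/2^j)$ candidates in round $j$ and $O(\lambda)$ rounds. The total is $O(\lambda^7\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:start}]
Reject if $|\sigma(a)|>k$. Otherwise run $\Test$ at the root, with the first shift of $a$, the least $\theta\in\cK$ with $\theta\ge b\lambda k$, and $\beta=\lfloor k\rfloor_\cB$. It accepts if $d(a)\le k$. If it accepts, then $d(a)\le\lambda(\theta+\beta)+k\le\alpha_0k$.

A call with $\theta\ge1$ takes $\theta\lambda^{O(1)}$ steps of its own, including its subcalls of threshold 0. The thresholds of all calls sum to at most $k\lambda^{8H+O(1)}\le kn^{0.8\gamma+o(1)}$.
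\end{proof}

\section{The core refinement algorithm}\label{sec:refine}

Let $\cA$ be a gap algorithm of integer quality $\alpha\le\alpha_0$. This section constructs an algorithm $\cA'$ that calls $\cA$. The parameter $q=\lambda^{\Omega(1)}$ is defined below.

\begin{theorem}\label{thm:refine}
The algorithm $\cA'$ is a gap algorithm of quality $1+O(\alpha/q)$.
\end{theorem}

Sections~\ref{sec:par}--\ref{sec:random} describe $\cA'$, and Section~\ref{sec:correct} proves the theorem. Sections~\ref{sec:time} and~\ref{sec:exposed} bound the work and locate the queries when the construction is iterated. Each iteration, called a \emph{stage}, has its own tags. We fix the randomness of $\cA$ and assume that all its answers are correct.

\subsection{The parameters}\label{sec:par}

Let $M=\lfloor\lambda^{1/100}\rfloor$. Choose a constant $P$ such that $B=M^P$ satisfies $B^{\gamma/2}\ge\alpha_0^2\lambda^{14}$. Put
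\[
q=\bigl\lfloor\lambda^{\gamma/(10^4\cdot3^P)}\bigr\rfloor,\qquad
\tau_h=q^{-5\cdot3^h}\ \ (0\le h\le P),\qquad m=\tau_P^{-2},\qquad
J=\lceil\lambda/q\rceil,\qquad\Lambda=2^{\lceil\sqrt\lambda\rceil}.
\]
Then $q^3m\le M^{\gamma/2}$ and $\lambda^{O(J)}=n^{o(1)}$. Also $\Lambda=n^{o(1)}$, and $\Lambda$ exceeds every fixed power of $\lambda$. A subproblem will be cut into $M$ parts, of which about $m$ are sampled. There will be $J$ passes.

\subsection{Elementary primitives}

{\bf Clocks.}
A \emph{clock} is specified by a positive integer $g$ and an interval $I_0$. Halve $I_0$ recursively down to unit intervals. For each resulting interval $[t_0,t_1]$, with $p=\lfloor(t_0+t_1)/2\rfloor$, and each $s\in g\mathbb Z$, we define a \emph{run} at shift $s$ as follows.

Say that $I$ \emph{passes} if $\cA$ accepts at threshold $3g$ the segment with times $I$ and both shifts $s$. A fixed binary search finds $p^+\in[p,t_1]$ such that $[p,p^+]$ passes, and either $p^+=t_1$ or $[p,p^++1]$ does not pass. Find $p^-\in[t_0,p]$ symmetrically. The run is $[p^-,p^+]$.

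Every run has $f\le6\alpha g$. Conversely, every $I\subseteq I_0$ of positive length with $f(I,s)\le3g$ lies in a run. To see this, take the smallest $[t_0,t_1]$ containing $I$. Then $p\in I$, and all subintervals of $I$ pass.

A \emph{hop} goes from $(t,s)$ to $(t',s)$, where $[t,t']$ lies in a run at shift $s$, and costs $6\alpha g$. For $I(a)\subseteq I_0$, let $W(a)$ be the least cost of traversing $a$ by hops and vertical edges. Like $d$, the function $W$ obeys the triangle inequality and is $1$-Lipschitz in each of the two shifts.

\begin{proposition}\label{prop:clock}
\begin{enumerate}
\item $d(a)\le W(a)\le8\alpha(d(a)+g)$.
\item Shrinking $I(a)$ while keeping the two shifts does not increase $W(a)$.
\item The value $\min\{W(a),w\}$ can be computed with $(1+w/g)^2\lambda^{O(1)}$ steps and calls to $\cA$. The calls use shifts within $w+2g$ of the first shift of $a$.
\end{enumerate}
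\end{proposition}
\begin{proof}
(1) A hop costs at least the distance between its ends, so $d\le W$. Now cut an optimal path into at most $d(a)/g+1$ parts of cost at most $g$. For a part with times $I$, let $s$ be the multiple of $g$ nearest to its first shift. Then $f(I,s)\le3g$, so one hop and at most $2g$ vertical edges replace the part.

(2) Replace every time on a path by the nearest time in the smaller interval.

(3) The first and last hops may be reached through a multiple of $g$ adjacent to the corresponding end shift, so we may assume that both shifts are multiples of $g$. By (2), the times reachable at shift $s$ with cost at most $cg$ form an interval. As in~\cite{LV}, compute its right end from the right ends for $(c-1,s)$, $(c-1,s\pm g)$ and $(c-6\alpha,s)$, taking the longest hop from the last of these. A time lies in $O(\lambda)$ intervals of the halving, so the longest hop is found with $O(\lambda^2)$ calls.
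\end{proof}

\noindent{\bf The learner.}
Let $\emptyset\ne\Pi\subseteq E_1\times\dots\times E_M$, where $|E_i|\le Q$, and let $G>0$. A \emph{loss} $S$ assigns a number to each element of each $E_i$. For $p\in\Pi$ put $S(p)=\sum_iS(p_i)$. For a distribution $\pi$ on $\Pi$ with marginals $\pi_i$, write $\langle\pi,S\rangle=\sum_i\langle\pi_i,S\rangle$ for the mean of $S$. Define
\[
\Phi(S)=\min_\pi\Bigl(\langle\pi,S\rangle+G\sum_i\KL(\pi_i\,\|\,\mathrm{uniform})\Bigr).
\]
Given losses $\ell_1\ge\ell_2\ge\cdots$ with partial sums $S_j$, the \emph{learner} outputs $Y_j=\Phi(S_j)-\Phi(S_{j-1})$. With one coordinate this is the mix loss of Vovk's aggregating algorithm~\cite{Vovk}. The \emph{spread} of a function is its maximum minus its minimum.

\begin{proposition}\label{prop:learn}
\begin{enumerate}
\item $\min_\Pi\ell_j\le Y_j\le\max_\Pi\ell_j$, and $Y_j$ is a nondecreasing function of $\ell_j$.
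\item $Y_{j+1}\le Y_j$.
\item $\sum_{j\le J}Y_j\le S_J(p)+MG\ln Q$ for every $p\in\Pi$.
\item Let $\pi$ attain $\Phi(S)$. Let $D\ge0$ have spread at most $\epsilon G$ on each $E_i$, where $\epsilon\le1$. Then
$\langle\pi,D\rangle\le\Phi(S)-\Phi(S-D)\le(1+\epsilon)\langle\pi,D\rangle$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from the definition. For (2), monotonicity and concavity of $\Phi$ give
\[
Y_{j+1}\le\Phi(S_j+\ell_j)-\Phi(S_j)\le\Phi(S_j)-\Phi(S_j-\ell_j)=Y_j .
\]
For (3), use $\Phi(0)\ge0$ and the point mass at $p$.

The lower bound in (4) follows by using $\pi$ for $S-D$. For the upper bound, note that $\pi_i$ is positive on every element that occurs in $\Pi$, because entropy has infinite slope at 0. The objective at $\pi'$, minus $G\sum_i\KL(\pi_i'\|\pi_i)$, is affine in $\pi'$, and by first-order optimality it is least at $\pi$. So the objective at $\pi'$ is at least
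\begin{equation}\label{eq:three}
\Phi(S)+G\sum_i\KL(\pi_i'\|\pi_i).
\end{equation}
The Gibbs variational principle now gives $\Phi(S)-\Phi(S-D)\le\sum_iG\ln\langle\pi_i,e^{D/G}\rangle$. In each term factor out the minimum of $D$, and use $e^z\le1+(1+\epsilon)z$ for $0\le z\le\epsilon$.
\end{proof}

\subsection{The architecture: problems and tubes}

A \emph{problem} is a segment $a$ together with a clock $(g,I_0)$, where $I(a)\subseteq I_0$ and $g$ is a power of $\Lambda$. For each problem we define estimates
\[
W(a)=U_0(a)\ge U_1(a)\ge\dots\ge U_J(a)\ge0 ,
\]
and $j$ is called the \emph{pass}. The problem is \emph{small} if $W(a)<\Lambda g$, and \emph{large} otherwise.

For a small problem with $g=1$, set $U_j(a)=d(a)$ for $j\ge1$. The algorithm of~\cite{LV} computes this with $O(\Lambda^2)$ longest common prefix computations, and each is a binary search with queries of tolerance 0 inside $I(a)$. For a small problem with $g>1$ we \emph{change the clock}: $U_j(a)$ is the minimum of $W(a)$ and the $j$th estimate of $a$ under the clock $(g/\Lambda,I(a))$.

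Now fix a large problem $a_0$. Put
\[
w_h=W(a_0)/M^h,\qquad r_h=w_h/M^2,\qquad Z_h=\tau_hw_h,\qquad\delta=\lfloor w_P/(\alpha\lambda^3)\rfloor .
\]
For $h\le P$, all of these exceed $\alpha g$ by more than any fixed power of $\lambda$. The \emph{grid shifts} are the multiples of $\delta$ and the two shifts of $a_0$.

We build a tree of \emph{tubes}, of depth at most $P$. A tube of depth $h$ has a segment $c$ as its \emph{center}. Its \emph{entries} are the segments with the same times as $c$ whose two shifts are grid shifts within $r_h$ of those of $c$. The root has center $a_0$. We will maintain
\begin{equation}\label{eq:size}
W(c)=(1+O(q/M))\,w_h ,
\end{equation}
so that every entry has $w_h/2\le W\le3w_h/2$.

\medskip\noindent{\bf Cuts.}
Let $h<P$. The tube is \emph{steep} if $W(c)-|\sigma(c)|<w_h/q$. A steep tube has no children.

Otherwise write $c=(u_0,v_0)$, with $u_0=(t_0,s_0)$ and $v_0=(t_M,s_M)$. For $0<i<M$, let $s_i-s_0$ be $i\sigma(c)/M$ rounded toward zero. Let $t_i$ be the largest $t\le t_M$ with $W(u_0,(t,s_i))\le iW(c)/M$. It exists because $t_0$ qualifies, and it is found by binary search. We have
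\begin{equation}\label{eq:cuts}
W(u_0,(t_i,s_i))=iW(c)/M+O(\alpha g).
\end{equation}
If $t_i<t_M$, this follows from maximality, since one unit of time costs $O(\alpha g)$. If $t_i=t_M$, it follows from $W(u_0,(t_M,s_i))\ge W(c)-|s_M-s_i|$.

The times $t_i$ increase strictly. If $t_{i+1}\le t_i$, then Proposition~\ref{prop:clock}(2) would give $W(u_0,(t_{i+1},s_{i+1}))\le iW(c)/M+|\sigma(c)|/M+1$. This contradicts~\eqref{eq:cuts}, as the tube is not steep. We call $[t_{i-1},t_i]$ the $i$th \emph{layer}.

\medskip\noindent{\bf Chains.}
A \emph{chain} for an entry $a=(u,v)$ is a sequence $u=p_0,p_1,\dots,p_M=v$ in which $p_i$ has time $t_i$ and a grid shift within $3w_h$ of the shift of $u$. Its \emph{pieces} are the segments $a_i=(p_{i-1},p_i)$. By Proposition~\ref{prop:clock}(2), $W(a_i)\le10w_h$.

Define $\Psi=2W+\sigma^2/W$, reading $0/0$ as 0. Write $W_i=W(a_i)$, $\sigma_i=\sigma(a_i)$ and $\vartheta=\sigma(a)/W(a)$. Expanding the squares shows that
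\begin{equation}\label{eq:excess}
\sum_i\Psi(a_i)-\Psi(a)=(2-\vartheta^2)\Bigl(\sum_iW_i-W(a)\Bigr)+\sum_i\frac{(\sigma_i-\vartheta W_i)^2}{W_i}.
\end{equation}
Both terms on the right are nonnegative. The chain is \emph{straight} if~\eqref{eq:excess} is at most $w_h/M^8$, and \emph{bent} otherwise.

The \emph{guide} of $a$ is a chain that minimizes~\eqref{eq:excess}, found by dynamic programming. The entry is \emph{guided} if its guide is straight. In that case, round the shifts of the $i$th piece of the guide down to multiples of $\lfloor r_{h+1}/2\rfloor$. The result is the center of a child tube $N_i(a)$. Children with the same center are identified. Let $\Pi(a)$ be the set of chains for $a$ whose $i$th piece is an entry of $N_i(a)$ for every $i$.

\begin{lemma}\label{lem:tube}
Every straight chain for $a$ belongs to $\Pi(a)$. The children satisfy~\eqref{eq:size}, and there are $O(q^2M)$ of them in each layer.
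\end{lemma}
\begin{proof}
Since $W(a)-|\sigma(a)|\ge w_h/q-4r_h$, we have $1-|\vartheta|\ge1/(4q)$. Put $\xi=w_h/M^4$. For a straight chain, \eqref{eq:excess} and the Cauchy--Schwarz inequality give
\[
\sum_iW_i\le W(a)+\xi,\qquad\sum_i|\sigma_i-\vartheta W_i|\le2\xi .
\]
The first bound and the triangle inequality give $0\le\sum_{l\le i}W_l-W(u,p_i)\le\xi$. Let $s_u$ be the shift of $u$, and put
\[
\phi_i(s)=s-s_u-\vartheta\,W(u,(t_i,s)).
\]
Then $|\phi_i|\le3\xi$ at the shift of $p_i$. But $\phi_i$ increases by at least $1/(4q)$ per unit of $s$. So two straight chains differ at each cut by at most $24q\xi\le r_{h+1}/4$. Comparison with the guide proves the first claim.

The ends of $a$ are within $r_h$ of those of $c$, so~\eqref{eq:cuts} gives $\phi_i(s_i)=O(r_h)$. Hence $p_i$ has shift $s_i+O(qr_h)$. It follows that $W(u,p_i)=iW(c)/M+O(qr_h)$, and so $W_i=W(c)/M+O(qr_h)$. Since $qr_h=(q/M)w_{h+1}$ and $P$ is constant, this proves~\eqref{eq:size}.

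The first shift of a child center $c'$ in layer $i$ thus has $O(qr_h/r_{h+1})=O(qM)$ possible values. Put $\vartheta_0=\sigma(c)/W(c)$, which does not depend on $a$. Since $\vartheta_0=\vartheta+O(M^{-2})$, we have
\[
\sigma(c')-\vartheta_0W(c')=O(r_{h+1}).
\]
With the first shift fixed, the left side increases by at least $1/(2q)$ per unit of the second shift. This leaves $O(q)$ values for the second shift.
\end{proof}

The whole tree, with its entries and the pieces of all their chains, therefore has size $\lambda^{O(1)}$. A tube of depth $P$ has at most $\alpha^2\lambda^6$ entries.

\subsection{The mechanics of a pass}

For an entry $a$ of a tube of depth $h$, and for $1\le j\le J$, we define four values. The algorithm will not compute all of them. Pieces and entries are regarded as problems under the clock of $a_0$.

\begin{description}
\item[Lagged value] (for $h<P$). In a steep tube, $L_j(a)=W(a)$. Otherwise $L_j(a)$ is the minimum of $W(a)$ and of $\sum_iU_{j-1}(a_i)$ over all chains for $a$. In this sum a \emph{negligible} piece, meaning one with $W(a_i)\le\delta$, is charged $W(a_i)$ instead.
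\item[Learned value] (for guided $a$). $Y_j(a)$ is the $j$th output of the learner on $\Pi(a)$ with $G=w_{h+1}/q^3$. The set $E_i$ consists of the entries of $N_i(a)$, and the loss $\ell_j$ is their smoothed value $V_j$.
\item[Raw value.] If $h=P$, then $X_j(a)=U_j(a)$. If $h<P$ and $a$ is not guided, then $X_j(a)=L_j(a)$. If $a$ is guided, $X_j(a)$ is the output of the learner with one coordinate, $G=Z_h$, and two elements with losses $Y_j(a)$ and $L_j(a)$. Thus
\begin{equation}\label{eq:raw}
e^{-X_j(a)/Z_h}=p\,e^{-Y_j(a)/Z_h}+(1-p)\,e^{-L_j(a)/Z_h},
\end{equation}
where $p\in(0,1)$ is determined by earlier passes.
\item[Smoothed value.] With the average taken over the entries $a'$ of the same tube,
\begin{equation}\label{eq:smooth}
e^{-V_j(a)/Z_h}=(1-1/\lambda)\,e^{-X_j(a)/Z_h}+(1/\lambda)\mathop{\mathrm{avg}}_{a'}e^{-(X_j(a')+4r_h)/Z_h}.
\end{equation}
\end{description}

\begin{lemma}\label{lem:values}
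We have $0\le V_{j+1}\le V_j\le2w_h$ and $V_j\le X_j+2Z_h/\lambda$. On each tube, $V_j$ has spread $O(Z_h\log\lambda)$. If all the estimates $U$ that are used are at least $d$, then $V_j\ge d$.
\end{lemma}
\begin{proof}
Keeping only the first term of~\eqref{eq:smooth} gives $V_j\le X_j+2Z_h/\lambda$. Keeping only the term of a minimizing $a'$ gives $V_j\le\min X_j+4r_h+O(Z_h\log\lambda)$. Since $V_j\ge\min X_j$ and $r_h\le Z_h$, the spread is as claimed.

The other claims follow by induction up the tree from Proposition~\ref{prop:learn}(1,2). Note that $V_j(a)$ lies between the least and the greatest of $X_j(a)$ and the numbers $X_j(a')+4r_h$. This gives $V_j\le(3/2+4(P-h+1)/M^2)w_h$. For the lower bound use $d(a)\le d(a')+4r_h$.
\end{proof}

Every problem that is referred to here has $W\ge\delta\ge\Lambda g/\lambda^{O(1)}$. By Proposition~\ref{prop:clock}(1), a change of clock multiplies its value of $W$ by a factor in $[1/(16\alpha),16\alpha]$. In particular, the problem is large after the change.

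\subsection{The use of randomization}\label{sec:random}

To compute $U_j(a_0)$, the algorithm builds the tree. It then recursively computes $U_i$, for all $i<j$, on $a_0$, on all entries of depth $P$, and on all pieces that are not negligible.

Let $\bar V_j$ and $\bar Y_j$ be the values that $V_j$ and $Y_j$ would take if the entries of depth $P$ had $U_j=U_{j-1}$. The algorithm knows these values. Lemma~\ref{lem:values} applies to them too, and $V_j\le\bar V_j$. For $j\ge2$ we also have $\bar V_j\le V_{j-1}$. So the \emph{drop} $D_j=\bar V_j-V_j$ satisfies
\begin{equation}\label{eq:drops}
\sum_{j\le J}D_j(a_0)\le2w_0 .
\end{equation}
We estimate the drop with small \emph{relative} bias. We omit the index $j$.

Put $\Delta=\bar Y-Y\in[0,2w_h]$, a vector indexed by the guided entries of a tube. By~\eqref{eq:raw} and~\eqref{eq:smooth}, $D(a)=\cF_a(\Delta)$, where
\[
\cF_a(z)=Z_h\ln\Bigl(\mu_0+\sum_{a'}\mu_{a'}e^{z(a')/Z_h}\Bigr)
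\]
and $\mu$ is a known probability vector depending on $a$. For guided $a$, let $\pi^a$ attain $\Phi(V_1+\dots+V_{j-1}+\bar V_j)$ in the learner of $a$. This is known as well.

\medskip\noindent{\bf The sampler.}
On a tube, the sampler returns a vector $\widehat D$ indexed by the entries. On a steep tube it returns 0. At depth $P$ it computes $U_j$ on all entries and returns $D$ exactly. On any other tube it does the following.
\begin{enumerate}
\item Let $K_i$ be a longest dyadic subinterval of layer $i$. \emph{Mark} the layer if $\chi(\iota,K_i,s)\le m/M$, where $s$ is the first shift of $a_0$. If more than $2m$ layers are marked, unmark all of them.
\item Run the sampler on all children in the marked layers.
\item For guided $a$ put $\widehat\Delta(a)=\frac Mm\sum_{i\text{ marked}}\langle\pi_i^a,\widehat D_{N_i(a)}\rangle$. Return $\widehat D(a)=\cF_a(\widehat\Delta)$ for all entries $a$.
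\end{enumerate}
We run the sampler $\lambda^7$ times from the root. The tag is
\[
\iota=(\text{stage},\ g,\ \lfloor\log_2w_0\rfloor,\ j,\ \text{repetition},\ h).
\]
Within this stage, the estimates of subproblems use only tags with a smaller $j$, or a smaller $g$, or a smaller $\lfloor\log_2w_0\rfloor$. The marks are therefore independent of all the values defined above, and we condition on those values. By induction, $0\le\widehat D\le2^{P-h+1}w_h$.

\begin{lemma}\label{lem:sample}
At depth $h$, we have $e^{-\tau_h}D\le\E\widehat D\le e^{\tau_h}D$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:scale}
\cF_a(cz)\ge c^{5/\tau_h}\cF_a(z)\qquad\text{for }0<c\le1\text{ and }0\le z\le4w_h .
\end{equation}
Write $\cF_a(cz)/Z_h=\psi(c)=\ln\E_\mu e^{cR}$, where $0\le R\le4/\tau_h$. The inequality $re^r\le(1+r)(e^r-1)$ gives
\[
c\,\psi'(c)\le(5/\tau_h)(1-e^{-\psi(c)})\le(5/\tau_h)\,\psi(c).
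\]
Integrating gives~\eqref{eq:scale}.

The lemma is trivial at depth $P$ and in steep tubes. For any other tube we use induction. Put $\Delta^*(a)=\sum_i\langle\pi_i^a,\E\widehat D_{N_i(a)}\rangle$. By Lemma~\ref{lem:values}, the drops in a child have spread $O(Z_{h+1}\log\lambda)\le q^4\tau_{h+1}G$. Proposition~\ref{prop:learn}(4) and the induction hypothesis therefore give
\[
e^{-(q^4+1)\tau_{h+1}}\Delta\le\Delta^*\le e^{\tau_{h+1}}\Delta .
\]
Put $\epsilon=2q^4\tau_{h+1}$.

Given that a layer is marked, it is later unmarked with probability at most $e^{-m/3}$. Hence $\E\widehat\Delta\ge e^{-\epsilon}\Delta$. As $\cF_a$ is convex and nondecreasing, $\E\widehat D(a)\ge\cF_a(e^{-\epsilon}\Delta)$.

For the upper bound we may omit the unmarking in this tube. Different layers use disjoint sets of keys, so $\widehat\Delta(a')/Z_h$ is then a sum of independent terms. Each lies in $[0,2^P/(m\tau_h)]\subseteq[0,\tau_P]$. Consequently
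\[
\E\,e^{\widehat\Delta(a')/Z_h}\le\exp\bigl((1+\tau_P)\Delta^*(a')/Z_h\bigr)\le\exp\bigl(e^{\epsilon}\Delta(a')/Z_h\bigr).
\]
Concavity of the logarithm gives $\E\widehat D(a)\le\cF_a(e^{\epsilon}\Delta)$.

Now apply~\eqref{eq:scale} to both bounds, and note that $5\epsilon/\tau_h=10q^4\tau_h^2\le\tau_h$.
\end{proof}

Let $D^*$ be the mean of the $\lambda^7$ samples of $\widehat D(a_0)$. We define
\[
U_j(a_0)=\min\bigl\{U_{j-1}(a_0),\ \max\{0,\ \bar V_j(a_0)-(1-\tau_0)D^*+2w_0/\lambda^2\}\bigr\}.
\]
By Hoeffding's inequality, w.h.p.\ $D^*$ is within $w_0/\lambda^2$ of its expectation. Then, even if the innermost expression is computed with an error of $w_0/\lambda^2$, we have at $a_0$
\begin{equation}\label{eq:output}
\min\{U_{j-1},V_j\}\le U_j\le V_j+2\tau_0D_j+4w_0/\lambda^2 .
\end{equation}
From now on we assume~\eqref{eq:output} for all problems.

This numerical precision is attainable in time $\lambda^{O(1)}$. The marginals of a distribution on $\Pi(a)$ form a unit flow in a layered graph of size $\lambda^{O(1)}$. So $\Phi$ is a convex program of that size, and it can be solved to error $n^{-C}$ for any constant $C$. By~\eqref{eq:three} and Pinsker's inequality, a nearly optimal solution has nearly the correct marginals. Errors in values grow by at most a factor $n^{O(1)}$ at each of the $P$ levels, so a large enough $C$ suffices.

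\subsection{Correctness}\label{sec:correct}

{\bf Soundness.} By Lemma~\ref{lem:values}, \eqref{eq:output} and induction over the recursion, $U_j(a)\ge d(a)$ for every problem.

\medskip\noindent{\bf Completeness.}
For a problem put $A(a)=\sum_{j=1}^JU_j(a)$. For an entry of a tube put $A'(a)=\sum_{j=1}^JV_j(a)$. By~\eqref{eq:drops}, \eqref{eq:output} and Lemma~\ref{lem:values},
\begin{equation}\label{eq:convert}
A(a_0)\le A'(a_0)+O(w_0/q^5),\qquad A'(a)\le A(a)+2Z_P\ \text{ at depth }P.
\end{equation}

Let $a$ be an entry of depth $h<P$. If its tube is steep, then $W(a)-d(a)\le W(a)-|\sigma(a)|\le2w_h/q$. Hence
\begin{equation}\label{eq:steep}
A'(a)\le(1+O(1/q))\,J\,d(a).
\end{equation}
Otherwise take an optimal path for $d(a)$, choose a vertex on it at each inner cut, and round its shift to the grid. The result is a chain with $\sum_id(a_i)\le d(a)+2M\delta$. We say that $a$ \emph{splits} into the pieces of this chain.

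If the chain is straight, then $a$ is guided and the chain lies in $\Pi(a)$. Proposition~\ref{prop:learn}(3), applied to both learners, gives
\begin{equation}\label{eq:straight}
A'(a)\le\sum_iA'(a_i)+O(w_hq^{-3}\log\lambda).
\end{equation}
If it is bent, we compare with the lagged value instead. The first pass costs at most $W(a)$, and the negligible pieces cost at most $JM\delta\le w_h/\lambda^2$. So
\begin{equation}\label{eq:bent}
A'(a)\le\sum_{a_i\text{ not negligible}}A(a_i)+2W(a).
\end{equation}

\begin{lemma}\label{lem:epoch}
Let $a_0$ be a large problem with $d=d(a_0)\le\Lambda^2g$. Suppose that $A(a)\le C\,d(a)$ for all small problems $a$ that arise from it under the same clock. Then
\[
A(a_0)\le\Bigl((1+1/\lambda)\max\{C,\ (1+O(1/q))J\}+O(\alpha\sqrt\lambda/q^2)\Bigr)d .
\]
\end{lemma}
\begin{proof}
Starting from $a_0$, grow a tree of segments, one split at a time. A large problem is treated as an entry of its own root tube, and an entry of depth $P$ is treated as a problem. The pieces of a straight split are entries of child tubes, and those of a bent split are problems. We never split small problems, entries of steep tubes, or negligible pieces.

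Let $S_{\rm s}$ and $S_{\rm b}$ be the sums of $W$ over the segments that have so far had a straight split and a bent split, respectively. Let $S=S_{\rm s}+S_{\rm b}$, and let $W^*$ be the sum of $W$ over the current leaves. By the triangle inequality, every segment in the tree has $W\le W^*$.

Consider a moment at which $S\le2\alpha\lambda d$. Splitting $a$ increases the sum of $d(\cdot)+g$ over the leaves by at most $3M\delta\le6W(a)/(\alpha\lambda^3)$. Also $g\le d/\lambda^2$, because $a_0$ is large. Hence
\begin{equation}\label{eq:leaves}
\sum_{\text{leaves }a}(d(a)+g)\le(1+1/\lambda)\,d .
\end{equation}
So $W^*\le9\alpha d$, and there are at most $2\Lambda^2$ leaves.

\emph{Bent splits.} The sum of $\Psi$ over the leaves is at most $3W^*$. No split decreases it, and a bent split of $a$ increases it by at least $W(a)/(2M^8)$. Thus $S_{\rm b}=O(M^8\alpha d)$.

\emph{Straight splits.} Consider the sum of $W\log_2(20W^*/W)$ over the leaves, with $W^*$ frozen at its present value. If the pieces of $a$ all have $W\le cW(a)$, where $c\le20$, then splitting $a$ increases this sum by at least $-W(a)\log_2c$. We may take $c=1/2$ for a straight split and $c=20$ for a bent one. The sum starts nonnegative, and by concavity it is now at most $W^*\log_2(40\Lambda^2)$. Thus $S_{\rm s}\le5S_{\rm b}+O(\alpha\sqrt\lambda\,d)$.

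We have shown that $S\le2\alpha\lambda d$ implies $S=O(\alpha\sqrt\lambda\,d)$. The next split adds at most $W^*\le9\alpha d$ to $S$, so the hypothesis never fails. Each split adds at least 1 to $S$, so the process ends.

Now sum \eqref{eq:convert}, \eqref{eq:straight} and~\eqref{eq:bent} over the tree. The error terms total $O(S_{\rm s}/q^2+S_{\rm b}+W^*/q^5)=O(\alpha\sqrt\lambda\,d/q^2)$. The leaves are bounded by the hypothesis, by~\eqref{eq:steep} and by~\eqref{eq:leaves}.
\end{proof}

When $g=1$ the lemma applies with $C=J$. A small problem with $g>1$ has $d<\Lambda^2(g/\Lambda)$, so the lemma applies to it after the change of clock. There are $O(\sqrt\lambda)$ values of $g$. By induction on $g$, every large problem with $d(a)\le\Lambda^2g$ satisfies
\begin{equation}\label{eq:final}
U_J(a)\le A(a)/J\le\bigl(1+O(1/q)+O(\alpha\lambda/(q^2J))\bigr)d(a)\le(1+C_1\alpha/q)\,d(a),
\end{equation}
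for a constant $C_1$.

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
On input $(a,k)$ with $k<\Lambda$, the algorithm $\cA'$ decides exactly, using~\cite{LV}. Otherwise it takes the clock $(g,I(a))$, where $g$ is the power of $\Lambda$ with $\Lambda g\le k<\Lambda^2g$. It accepts if $W(a)\le k$ and rejects if $W(a)>16\alpha k$. Both answers are correct by Proposition~\ref{prop:clock}(1). In the remaining case the problem is large, and $\cA'$ accepts exactly when $U_J(a)\le(1+C_1\alpha/q)k$. This is correct by soundness and~\eqref{eq:final}.
\end{proof}

\subsection{Time analysis}\label{sec:time}

Apply Theorem~\ref{thm:refine} repeatedly to $\cA_0$, rounding the quality up each time. After a constant number of stages the quality is 2. One more stage gives a gap algorithm $\cA^*$ of quality $1+O(1/q)$. In the rest of the paper we consider one run of $\cA^*$, with threshold $k\le n$, on the segment $((0,0),(|x|,|y|-|x|))$.

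The \emph{size} of a call is its threshold for a gap algorithm or for $\Test$, and it is $W(a)$ for an evaluation of $U_j(a)$. Outside $\cA_0$, a call makes subcalls of the following kinds.
\[
\begin{array}{l|c|c}
\text{kind of subcall}&\text{number}&\text{ratio of sizes}\\ \hline
\text{\emph{sampled}: same pass, at depth }P&\le B^{1+\gamma}&[1/(2B),\,2/B]\\
\text{earlier pass}&\lambda^{O(1)}&[\lambda^{-O(1)},\,10]\\
\text{creation of a clock}&\le1&[1/(16\alpha),\,16\alpha]\\
\text{\emph{clock test}: call to the previous stage}&n^{o(1)}&[n^{-o(1)},\,1]
\end{array}
\]
The first count is $\lambda^7\cdot(2m\cdot O(q^2M))^P\cdot\alpha^2\lambda^6\le B^{1+\gamma}$, by Lemma~\ref{lem:tube}. For the last row, note that $W/g\le16\alpha\Lambda^2$ when a clock is created. This ratio grows by at most $10^J=n^{o(1)}$ while the clock is in use, and Proposition~\ref{prop:clock}(3) applies. Apart from its subcalls, each of these calls takes $n^{o(1)}$ steps.

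\begin{lemma}\label{lem:time}
W.h.p.\ the run uses $kn^{O(\gamma)}$ steps and matching queries, and the sizes of all calls sum to $kn^{O(\gamma)}$. All shifts used below a call of size $z\ge1$ lie within $zn^{o(1)}$ of its first shift.
\end{lemma}
\begin{proof}
Consider a path of nested calls that has not yet descended into $\Test$. It has $O(J)$ steps to earlier passes, $O(\sqrt\lambda)$ creations of clocks and $O(1)$ clock tests. Together these change the size by a factor $n^{\pm o(1)}$. Sizes on the path are at least 1. So its number $R$ of sampled steps is at most $2\log_Bn=o(\lambda)$, and it ends at size
\begin{equation}\label{eq:path}
kB^{-R}n^{\pm o(1)}.
\end{equation}
There are at most $B^{(1+\gamma)R}n^{o(1)}$ paths with a given $R$. Their final sizes thus sum to $kn^{O(\gamma)}$. The analysis of Theorem~\ref{thm:start} accounts for the calls inside $\cA_0$.

A call of size $z$ moves shifts by $O(z)$. Its descendants have size at most $zn^{o(1)}$, since thresholds in $\Test$ at most double at each of $H=o(\lambda)$ levels. Paths have length $O(\lambda)$, which gives the last claim.
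\end{proof}

\subsection{Where the queries fall}\label{sec:exposed}

Put $\omega=1$ in one-sided mode and $\omega=1/2$ in two-sided mode.

\begin{lemma}\label{lem:exposed}
For each $\beta\in\cB$ there are sets $E^x_\beta,E^y_\beta\subseteq\mathbb Z$, determined by the shared random variables alone, with these properties.
\begin{enumerate}
\item Each of them contains any given integer with probability at most $n^{O(\gamma)}((\beta+1)/k)^\omega$.
\item W.h.p., for every query $\Match(I,s,\beta)$ of the run, all positions of $I$ lie in $E^x_\beta$.
\item In two-sided mode, w.h.p.\ all positions of $I+s$ lie in $E^y_\beta$, apart from $kn^{O(\gamma)}$ exceptional positions in the whole run.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the path of calls that leads to the query. For each clock test on it, delete the steps between the creation of that clock and the test. A clock tests only subintervals of the interval for which it was created, so the intervals on the remaining path are nested. The threshold $3g$ of the test is within a factor $n^{o(1)}$ of the size at creation. So~\eqref{eq:path} still holds, with $R$ the number of sampled steps that remain.

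List the pairs (tag, key) along this path. Each sampled step contributes its $P$ marked layers, and each step inside $\Test$ contributes its probe. The list has the following form.
\begin{itemize}
\item All tags are distinct. Two sampled steps with the same stage, $g$ and pass have only sampled steps between them, so their values of $\lfloor\log_2w_0\rfloor$ differ.
\item First come at most $2\log_Bn$ groups of $P$ pairs. The tags in a group differ only in $h$. The lengths of the keys are nonincreasing, because the layers are nested.
\item Then come at most $H$ probes, with keys of lengths $b^{H-1},b^{H-2},\dots$.
\end{itemize}
Moreover $I$ lies within distance $2|K|$ of each key $K$ in the list. For a layer this holds because $K$ is a longest dyadic subinterval.

Let $\chi_1,\chi_2,\dots$ be the values of $\chi$ on the list. Those of a sampled step are at most $m/M$, so their product is at most $B^{\gamma/2-1}$. A probe with $\nu=2\chi$ turns a tolerance $\beta'$ into some $\beta''\ge\lfloor\beta'\nu\rfloor_\cB$, and then $\beta''+1\ge(\beta'+1)\chi/2$. A run of $\cA_0$ starts with a tolerance within a factor $n^{o(1)}$ of its threshold, and exact computations occur only at sizes below $\Lambda$. With~\eqref{eq:path}, these facts give
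\begin{equation}\label{eq:product}
\prod_i\chi_i\le n^{2\gamma}(\beta+1)/k .
\end{equation}

Put $z=(n^{2\gamma}(\beta+1)/k)^\omega$. Say that a list is \emph{near $t$} if it has the above form and $t$ lies within $4|K|$ of each of its keys $K$. Let $t\in E^x_\beta$ if some list near $t$ has $\prod\chi_x\le z$. Define $E^y_\beta$ in the same way with $\chi_y$.

(1) Lists have length at most $l=O(\lambda/\log\lambda)$. Near a given $t$ there are $\binom{\lambda+l}{l}2^{O(l)}=n^{o(1)}$ choices of keys. There are at most $\lambda^{10}\le B^{\gamma/2}$ choices of tag per group and $\lambda^4$ per probe, hence $n^{O(\gamma)}$ in all. The variables on one list are independent, and each has $\E\chi_x^{\gamma-1}=1/\gamma$. By Markov's inequality their product is at most $z$ with probability at most $z^{1-\gamma}\gamma^{-l}\le zn^{\gamma+o(1)}$. A union bound proves (1).

(2) This follows from~\eqref{eq:product}, since $\chi_x\le\chi^\omega$.

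(3) Suppose that the key $K$ was used by a call with first shift $s_0$. Its $\chi_y$-variable has the key $K'=K+|K|\lfloor s_0/|K|\rfloor$ and is at most $\chi^{1/2}$. If $|s-s_0|\le|K|$, then $I+s$ lies within $4|K|$ of $K'$. If this holds for all keys on the list, \eqref{eq:product} places the positions of $I+s$ in $E^y_\beta$.

Otherwise $|K|<|s-s_0|\le z_0n^{o(1)}$ for some key, where $z_0$ is the size of its call. Then $I+s$ lies in a fixed interval of length $z_0n^{o(1)}$ around $K+s_0$. Each call has $\lambda^{O(1)}$ keys. By Lemma~\ref{lem:time}, these intervals have total length $kn^{O(\gamma)}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:gap} and~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Proposition~\ref{prop:graph}, the run of $\cA^*$ solves the gap problem with quality $1+O(1/q)$. Section~\ref{sec:match} implements $\Match$ with independent randomness. Outside an event of probability $n^{-\omega(1)}$, all its answers are valid. Outside such an event, the expected total time is also at most $n^{O(\gamma)}(n/k+\sqrt{nk})$ in one-sided mode and $n^{O(\gamma)}(n/\sqrt k+k)$ in two-sided mode.

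Choose the better mode, and stop the run at ten times its bound. Take $\gamma$ small in terms of $T$, and then $\zeta$ small in terms of $\gamma$. The finitely many excluded values of $n$ are handled exactly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Theorem~\ref{thm:gap} with $2T$, and let $1+\epsilon$ be its quality. Reduce its error to $n^{-2}$ by majority vote. Consider the thresholds $k_{-1}=0$ and $k_i=\min\{(1+\epsilon)^i,n\}$, up to the first that equals $n$. The threshold 0 is decided by comparing the strings, and we assign it the cost $F(n,1)$.

Since $F$ is not monotone, we test the thresholds \emph{in order of increasing cost} $F(n,k_i)$. If 0 is accepted, output 0. If at some point $k_{i-1}$ has been rejected and $k_i$ accepted, output $U=(1+\epsilon)k_i$.

Suppose that all answers are correct. If $d=0$, the output is 0 and the time is $\tO(n^{1+1/(2T)})$. If $d\ge1$, such an $i$ exists, because 0 is rejected and $n$ is accepted. Any such $i$ satisfies $k_{i-1}<d\le(1+\epsilon)k_i$, so $d\le U\le(1+\epsilon)^2d$. Both thresholds have cost $O(F(n,d+1))$, and so does every threshold tested before them. There are $\lambda^{O(1)}$ thresholds. Decreasing $\zeta$ completes the proof.
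\end{proof}

\section{Approximate matching}\label{sec:match}

In both implementations, the answer to a query is a fixed function of the query and of random bits that are independent of the shared variables. We compute only the answers that are requested.

\subsection{One-sided mode}

A single query can be answered w.h.p.\ by comparing $\tO(1+|I|/(\beta+1))$ random positions. The next lemma handles all shifts together. It is a version of the periodicity-based matching tests of~\cite{KoS,BCFN}.

\begin{lemma}\label{lem:batch}
Given $I$, $\beta\ge0$ and $\rho\ge1$, in time $\tO(\rho+|I|/(\beta+1))$ one can w.h.p.\ answer $\Match(I,s,\beta)$ for all $|s|\le\rho$.
\end{lemma}
\begin{proof}
If $|I|\le8\rho$, use exact pattern matching~\cite{KMP}. Otherwise use it to find the set $S$ of shifts $|s|\le\rho$ at which both the first $4\rho$ and the last $4\rho$ symbols of $x_I$ match. Reject all other shifts. If $|S|\le1$, finish by sampling.

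Otherwise each difference of two elements of $S$ is a period of the first $4\rho$ symbols. By the Fine--Wilf theorem~\cite{FW}, so is their greatest common divisor $p$. Let $\tilde x$ be the $p$-periodic extension of these symbols. Fix $s_0\in S$ and write $I=[t_0,t_1]$. A \emph{fault} is a position $t$ of $I$ with $x_t\ne\tilde x_t$, or a position $t$ of $[t_0+\rho,t_1-\rho]$ with $y_t\ne\tilde x_{t-s_0}$. For $s\in S$, the number of mismatches is at most the number of faults. Look for a fault by sampling. If none is found, w.h.p.\ there are at most $\beta$ faults, and we accept all of $S$.

Suppose that a fault is found in $x$; the case of $y$ is symmetric. The first $2\rho$ positions of either range are free of faults. A binary search that reads $2\rho$ symbols per step therefore finds a fault $t$ that is preceded by $2\rho$ fault-free positions. These $2\rho+1$ symbols match at no more than one shift of $S$. Indeed, matches at $s<s'$ would give
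\[
x_t=y_{t+s}=x_{t+s-s'}=\tilde x_t .
\]
Find this shift by pattern matching, test it by sampling, and reject the others.
\end{proof}

By Lemma~\ref{lem:time}, the run uses only shifts with $|s|\le\rho=\lceil kn^\gamma\rceil$. Answers for other shifts are defined by direct sampling. Split the interval of a query into at most $2\lambda+2$ dyadic intervals $K$, and test each with tolerance $\beta/(2\lambda+2)$. Put $\mu=|K|/(\beta+1)$.

If $\mu\le\sqrt{n/k}$, sample directly and store the answer. Over all $kn^{O(\gamma)}$ queries this costs $n^{O(\gamma)}\sqrt{nk}$.

If $\mu>\sqrt{n/k}$, apply Lemma~\ref{lem:batch} once to $(K,\beta)$ and store the answers. This happens only if the last position of $K$ lies in $E^x_\beta$. For given $|K|$ and $\beta$, Lemma~\ref{lem:exposed} bounds the expected number of such $K$ by $n^{O(\gamma)}\,n/(k\mu)$. Each costs $\tO(\rho+\mu)$. The total is
\[
n^{O(\gamma)}(n/\mu+n/k)\le n^{O(\gamma)}(\sqrt{nk}+n/k).
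\]
There are $O(\lambda^2)$ pairs $(|K|,\beta)$, so this proves the bound for one-sided mode.

\subsection{Two-sided mode}

Here we compare residue classes modulo a random prime, an idea used for Hamming distance in~\cite{CGKKP}. For each $\beta\in\cB$, draw $\lambda^4$ independent pairs $(p,o)$. If $\beta\ge2$, then $p$ is a random prime in $[\beta/2,\beta]$; otherwise $p=1$. The offset $o$ is uniform modulo $p$. Put $r=\lceil\sqrt p\,\rceil$.

For a query $(I,s,\beta)$ and a pair $(p,o)$, write $s\bmod p=s_1r+s_0$ with $0\le s_0,s_1<r$. Check that $x_t=y_{t+s}$ for all positions $t$ of $I$ with $t\equiv o-s_0\pmod p$. Accept if the check succeeds for every pair.

Equal strings are accepted, and for $p=1$ the test is exact. Suppose that $\beta\ge2$ and that there are more than $\beta$ mismatches. Fix $\beta$ of them. A difference of two positions has at most $\lambda$ prime factors, and there are $\Omega(\beta/\lambda)$ choices of $p$. So the expected number of pairs of these positions that are congruent modulo $p$ is $O(\beta\lambda^2)$. With probability at least $1/2$, they then occupy $\Omega(p/\lambda^2)$ residue classes. The class $o-s_0$ is uniform, so w.h.p.\ one of the $\lambda^4$ checks fails.

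We perform the checks with Karp--Rabin fingerprints~\cite{KR} of $\lambda^2$ bits. Regard each residue class of $x$ or $y$ as a string. A substring of it is a union of $O(\lambda)$ dyadic blocks. Compute the fingerprint of a block on first use and store it. The time is then $\tO(1)$ per query, plus $\tO(1)$ per position read for each $(\beta,p,o)$.

For a given $(p,o)$ we read $x$ only in the $r$ classes $o-s_0$, and $y$ only in the $r$ classes $o+s_1r$. A given position lies in one of these classes with probability $O(1/\sqrt{\beta+1})$, independently of $E^x_\beta$ and $E^y_\beta$. Only $O(n+\rho)$ positions are within reach of the run. By Lemma~\ref{lem:exposed}, the expected number of positions read is at most
\[
n^{O(\gamma)}\Bigl(n\cdot\sqrt{\frac{\beta+1}{k}}\cdot\frac1{\sqrt{\beta+1}}+k\Bigr)=n^{O(\gamma)}\Bigl(\frac n{\sqrt k}+k\Bigr).
\]
Summing over the $O(\lambda^5)$ triples $(\beta,p,o)$ proves the bound for two-sided mode.

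\end{document}
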